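\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}

\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\SR}{\mathsf{M}}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{\ket{#1}\bra{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Beyond the Marton inner bound for classical-quantum broadcast channels}
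\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We improve the Marton inner bound of Radhakrishnan, Sen and Warsi for two-receiver classical-quantum broadcast channels in two ways. First, we prove a one-shot bound that contains theirs for every choice of auxiliary random variables; the coefficients $5$, $5$ and $11$ of the logarithmic penalties become $1$, $1$ and $2$. Second, we show that the asymptotic rate region can be enlarged by a constant factor, by reusing one hidden seed over many channel uses. On suitable classical-quantum channels this achieves $2-o(1)$ times the largest sum rate in the full three-auxiliary Marton region. On suitable classical channels it achieves $\frac43-o(1)$ times that sum rate. Both separations also hold against the $j$-letter Marton bound, for every fixed $j$, and both constants are optimal. The previously known separation came from a computer-certified two-letter gain of order $10^{-6}$ nats.
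\end{abstract}

\section{Introduction}
Alice holds two independent messages, one for Bob and one for Charlie. Her only link to them is a broadcast channel $\cN: x\mapsto\rho_x^{BC}$. When she enters a letter $x\in\cX$, Bob receives the system $B$ and Charlie the system $C$. If the outputs are classical we call them $Y$ and $Z$. We ask how long the two messages can be, both for one use of $\cN$ and per use over many independent uses. The answer to the second question is the capacity region $\cC(\cN)$. Throughout, alphabets and dimensions are finite and logarithms are binary.

\paragraph{Marton bound:} Given random variables $(W,U,V,X)$, send $X$ through the channel and consider the pairs $R_1,R_2\geq0$ with
\begin{align}
R_1&\leq I[WU;B],\label{m1}\\
R_2&\leq I[WV;C],\label{m2}\\
R_1+R_2&\leq \min\{I[W;B],I[W;C]\}\nonumber\\
&\qquad+I[U;B|W]+I[V;C|W]-I[U;V|W].\label{m3}
\end{align}
The Marton region $\cM(\cN)$ is the closure of the union of these sets. The next theorem is due to Marton~\cite{marton} for classical channels. For classical-quantum channels it is due to Savov and Wilde~\cite{sw} when $W$ is constant, and to Sen~\cite{sen} in general.

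\begin{theorem}\label{thm:marton}
Every classical-quantum broadcast channel satisfies $\cM(\cN)\subseteq\cC(\cN)$.
\end{theorem}

The theorem can also be applied to blocks of $j$ letters. We write
\[
\SR_j(\cN)=\tfrac1j\max\{R_1+R_2:(R_1,R_2)\in\cM(\cN^{\otimes j})\}
\]
for the resulting $j$-letter Marton sum rate.

Radhakrishnan, Sen and Warsi~\cite{rsw} proved a one-shot version. It refers to a distribution $p_{UV}$, a function $f:\cU\times\cV\to\cX$ and the state
\begin{equation}\label{state}
\rho^{UVBC}=\sum_{u,v}p_{UV}(u,v)\proj{u}\otimes\proj{v}\otimes\rho^{BC}_{f(u,v)}.
\end{equation}
Codes and the quantities $I_0^\eps$ and $I_\infty^\eps$ are defined in Section~\ref{sec:oneshot}.

\begin{theorem}[\cite{rsw}]\label{thm:rsw}
Let $\eps_\infty\leq\frac14$. An $(R_1,R_2,16\eps_0+40\tilde\eps)$-code exists if
\begin{align*}
R_1&\leq I_0^{\eps_0}[U;B]-5\log\tfrac1{\tilde\eps}-2,\\
R_2&\leq I_0^{\eps_0}[V;C]-5\log\tfrac1{\tilde\eps}-2,\\
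R_1+R_2&\leq I_0^{\eps_0}[U;B]+I_0^{\eps_0}[V;C]-I_\infty^{\eps_\infty}[U;V]-11\log\tfrac1{\tilde\eps}-5.
\end{align*}
\end{theorem}

\paragraph{Motivation:} Theorem~\ref{thm:rsw} can be improved in its dependence on the error, and in the rate region to which it leads. The second question is the more basic one. Until recently no classical channel was known on which Marton's region could be exceeded. Huang, Liu and Liu~\cite{hll} have now found one with $\SR_2>\SR_1$. Their example is built from a two-letter gain of about $3\times10^{-6}$ nats, certified by computer. It leaves open whether Marton's bound is always close to capacity, whether a bounded number of letters suffices, and whether quantum outputs make a difference. We answer these three questions.

\paragraph{Our results:} We begin with the one-shot bound.

\begin{theorem}\label{thm:oneshot}
Consider the state \eqref{state}. Let $\eps_1,\eps_2,\eps_\infty\in[0,1)$ and $\delta,\gamma\in(0,1]$, with $\eps_\infty+\gamma\leq\frac12$. Suppose that
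\begin{align}
R_1&\leq I_0^{\eps_1}[U;B]-\log\tfrac1\delta-6,\label{a1}\\
R_2&\leq I_0^{\eps_2}[V;C]-\log\tfrac1\delta-6,\label{a2}\\
R_1+R_2&\leq I_0^{\eps_1}[U;B]+I_0^{\eps_2}[V;C]-I_\infty^{\eps_\infty}[U;V]-2\log\tfrac1{\gamma\delta}-13.\label{a3}
\end{align}
Then there is an $(R_1,R_2,\eps)$-code with $\displaystyle\eps=\frac{\eps_1+\eps_2}{1-\eps_\infty-\gamma}+\delta$.
\end{theorem}

To compare with Theorem~\ref{thm:rsw}, which has content only for $40\tilde\eps\leq1$, take $\eps_1=\eps_2=\eps_0$, $\gamma=\frac14$ and $\delta=40\tilde\eps$. The penalties are then below $\log\frac1{\tilde\eps}+1$ for each rate and $2\log\frac1{\tilde\eps}+7$ for the sum, and the error is at most $4\eps_0+40\tilde\eps$.

Next, let Alice draw a seed $T$, which the receivers need not learn, and keep it for $k$ channel uses.

\begin{theorem}\label{thm:seed}
Let $(T,W,U,V,X)$ be random variables, and let $\rho_t^{WUVBC}$ be the state obtained by sending $X$ through $\cN$, conditioned on $T=t$. Let $k\geq1$. If $(kR_1,kR_2)$ satisfies \eqref{m1}--\eqref{m3} strictly for the state $\sum_tp_T(t)\,(\rho_t^{WUVBC})^{\otimes k}$, then $(R_1,R_2)\in\cC(\cN)$.
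\end{theorem}

The case $k=1$ is Marton's bound. In general this is Marton's bound for $\cN^{\otimes k}$ on a special family of distributions, so its validity is routine. What is new is how much the family gains. Our main result is that it can double the sum rate.

\begin{theorem}\label{thm:quantum}
For every integer $\ell\geq32$ there is a classical-quantum broadcast channel $\cN$, in which Bob receives a pure state of $\ell$ qubits and Charlie an $\ell$-bit function of the input, such that:
\begin{enumerate}
\item[(a)] Theorem~\ref{thm:seed}, with $W$ constant, achieves the pair $(\ell-5\log\ell-2,\ \ell-1)$;
\item[(b)] $\SR_j(\cN)\leq\ell+2\log(j\ell)+13$ for all $j\geq1$.
\end{enumerate}
\end{theorem}

On this channel Marton coding is hardly better than time division, although each receiver can be served almost as if the other were absent. The effect is quantum: for classical channels with one deterministic output, Marton's region is the capacity region~\cite{gp,marton}. With two noisy outputs, however, there is a large classical gap too.

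\begin{theorem}\label{thm:classical}
For all integers $\ell\geq2$ and $J\geq1$ there is a classical broadcast channel $\cN$, with both single-user capacities at most $\ell$, such that:
\begin{enumerate}
\item[(a)] Theorem~\ref{thm:seed}, with $W$ constant, achieves the pair $(\ell-2,\ \ell-2)$;
\item[(b)] $\SR_j(\cN)\leq\frac32\ell+\log\ell+8$ for all $j\leq J$.
\end{enumerate}
\end{theorem}

For fixed $j$ and $\ell\to\infty$, the ratios between the sum rates in (a) and (b) tend to $2$ and $\frac43$ respectively. No coding scheme gains a larger factor on any channel.

\begin{theorem}\label{thm:tight}
Every classical-quantum broadcast channel satisfies $\frac12\cC(\cN)\subseteq\cM(\cN)$. Every classical broadcast channel satisfies $\frac34\cC(\cN)\subseteq\cM(\cN)$.
\end{theorem}

\paragraph{Techniques:}
\begin{enumerate}
\item[(a)] In \cite{rsw} each message owns one band of codewords, which must be wide enough to make a covering failure rare. We give each message a sequence of narrow bands. Alice tries them in turn, and each attempt succeeds with constant probability. The receivers discount the later bands geometrically.
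\item[(b)] In Theorem~\ref{thm:quantum} the seed is a quantum state, and Bob's message is a string of unitaries applied to $k$ copies of it. Whatever the seed, the copies lie in the symmetric subspace, and this lets Bob decode. The choice of seed thus remains free to carry Charlie's message. For few copies the symmetric subspace is too large to help.
\item[(c)] In Theorem~\ref{thm:classical} the input is an edge of a bipartite graph, and each receiver sees a short random hash of one endpoint. Alice repeats the edge, so she pays the penalty $I[U;V]$ once for $k$ uses. The graph is dense enough for this to be cheap. A scheme on few letters would need a small dense subgraph, and the graph has none.
\end{enumerate}

\paragraph{Related work:} Sen~\cite{sen} extended Theorem~\ref{thm:rsw} to include a common message, with an error that is a fractional power of the smoothing parameter. Anshu, Jain and Warsi~\cite{ajw} gave an entanglement-assisted version. Cheng~\cite{cheng} proved a sharp bound for \emph{independent} $U$ and $V$, and we use his inequality for the pretty good measurement. Classical one-shot bounds were refined in \cite{yag,lcv,lyv,la}. Our encoder is a variant of the likelihood encoder of Yassaee, Aref and Gohari~\cite{yag}; see \cite{bgss} for a recent use with quantum outputs. We analyse it by the overcounting method of \cite{rsw}. Long candidate lists with decreasing priority also occur in the classical Poisson matching lemma of Li and Anantharam~\cite{la}.

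The closest work to Theorems~\ref{thm:quantum} and~\ref{thm:classical} is \cite{hll}, whose methods are different from ours. Beigi and Gohari~\cite{bg} showed that quantum auxiliary systems can be more powerful than classical ones. Tikku, Berta and Renes~\cite{tbr} found non-additivity for classical-quantum wiretap channels. Playing a structured multi-copy input against a generic single-copy bound is familiar from Hayden and Winter~\cite{hw}. Replacing the minimum in \eqref{m3} by an average is the weighted sum rate method of~\cite{ggny}. Theorem~\ref{thm:tight} combines the outer bound of Nair and El Gamal~\cite{ne} with randomized time division~\cite{hp,ne}.

\begin{remark}
Theorem~\ref{thm:oneshot} does not treat a common message, and for independent $U,V$ the constants in \cite{cheng} are better. The channels in Theorems~\ref{thm:quantum} and~\ref{thm:classical} are found by random choice and have very large input alphabets. We do not obtain a formula for the capacity region.
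\end{remark}

\section{The classical-quantum one-shot bound}\label{sec:oneshot}

\begin{definition}[Code]
Let $2^{R_1}$ and $2^{R_2}$ be positive integers. An $(R_1,R_2,\eps)$-code is a map $F:[2^{R_1}]\times[2^{R_2}]\to\cX$ together with POVMs $\{\Pi^B_{m_1}\}$ and $\{\Pi^C_{m_2}\}$, such that the average of $\tr[(\Id-\Pi^B_{m_1}\otimes\Pi^C_{m_2})\rho^{BC}_{F(m_1,m_2)}]$ over all $(m_1,m_2)$ is at most $\eps$. The region $\cC(\cN)$ is the closure of the set of rate pairs, per channel use, attained by codes for $\cN^{\otimes n}$ with error tending to zero.
\end{definition}

\begin{definition}[Smooth min and max R\'enyi information \cite{wr,rsw}]
\begin{align*}
I_0^\eps[U;B]&=\max\left\{-\log\tr[\Gamma(\rho^U\otimes\rho^B)]:\ 0\preceq\Gamma\preceq\Id,\ \tr[\Gamma\rho^{UB}]\geq1-\eps\right\},\\
I_\infty^\eps[U;V]&=\min_{\cG:\,p_{UV}(\cG)\geq1-\eps}\ \max_{(u,v)\in\cG}\log r(u,v),\qquad r(u,v)=\frac{p_{UV}(u,v)}{p_U(u)p_V(v)}.
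\end{align*}
\end{definition}

Letters of probability zero are discarded. In \cite{rsw} the constraints involving $1-\eps$ are strict. That can only decrease $I_0^\eps$ and increase $I_\infty^\eps$, so Theorem~\ref{thm:oneshot} holds under their convention too.

\begin{fact}[Cheng \cite{cheng}]\label{fact:pgm}
For $A,A'\succeq0$ and $0\preceq\Lambda\preceq\Id$, with inverses taken on the support,
\[
\tr\left[A(A+A')^{-1/2}A'(A+A')^{-1/2}\right]\leq\tr[A(\Id-\Lambda)]+\tr[A'\Lambda].
\]
\end{fact}

\subsection{Proof of Theorem~\ref{thm:oneshot}}
Abbreviate the three information quantities in the theorem by $I_0^B$, $I_0^C$ and $I_\infty$. Let $\cG$ attain $I_\infty$, and let $\tilde r$ equal $r$ on $\cG$ and $0$ elsewhere. The band widths are
\[
L_1=\lfloor\delta\,2^{I_0^B-R_1-6}\rfloor,\qquad L_2=\lfloor\delta\,2^{I_0^C-R_2-6}\rfloor.
\]
By \eqref{a1} and \eqref{a2} both are at least $1$, so rounding loses at most a factor $2$ in each. Hence \eqref{a3} gives
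\begin{equation}\label{eq:L}
L:=L_1L_2\geq\delta^2\,2^{I_0^B+I_0^C-R_1-R_2-14}\geq\frac{2^{I_\infty}}{2\gamma^2}.
\end{equation}

\paragraph{The random codebook:} Fix $n$ with $2^{-n}\leq\delta/4$. For all messages $m_1,m_2$, rounds $0\leq i<n$, and indices $a\in[L_1]$, $b\in[L_2]$, draw $U[m_1,i,a]\sim p_U$ and $V[m_2,i,b]\sim p_V$, all independently.

\paragraph{Encoding:} Given $(m_1,m_2)$, put
\[
\Theta_i=\frac1L\sum_{a,b}\tilde r(U[m_1,i,a],V[m_2,i,b]).
\]
Alice goes through the rounds in order. In round $i$ she selects $(a,b)$ with probability
\begin{equation}\label{eq:select}
\frac{\tilde r(U[m_1,i,a],V[m_2,i,b])}{L\max\{\Theta_i,1\}}\ \leq\ \frac{r(U[m_1,i,a],V[m_2,i,b])}{L},
\end{equation}
sends $f(U[m_1,i,a],V[m_2,i,b])$ and stops. With the remaining probability $1-\min\{\Theta_i,1\}$ she moves on. If all rounds fail she sends a fixed letter.

\paragraph{Decoding:} Let $\rho_u=\sum_vp(v|u)\rho^B_{f(u,v)}$. Bob attaches to the index $(m,i,a)$ the operator $A_{m,i,a}=(3/4)^i\rho_{U[m,i,a]}$. Let $\Sigma$ be the sum of all these operators. He measures with the elements $\Pi_{m,i,a}=\Sigma^{-1/2}A_{m,i,a}\Sigma^{-1/2}$, completed arbitrarily to a POVM, and outputs the first component of the outcome. Charlie does the same with his own codewords.

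\paragraph{Probability of error:} Fix $(m_1,m_2)$ and average over the codebook. Let $\cE_1$ be the event that all rounds fail. Let $\cE_2$ be the event that Alice selects $(a,b)$ in some round $i$ and Bob's outcome is not $(m_1,i,a)$. Define $\cE_3$ likewise for Charlie.

\paragraph{Consider $\cE_1$:} By \eqref{eq:L} and Lemma~\ref{lem:cover} in Section~\ref{sec:existence},
\[
\sigma:=\E\min\{\Theta_i,1\}\geq1-\eps_\infty-\gamma\geq\tfrac12.
\]
Given the codebook, Alice reaches round $i$ with probability $\phi_i=\prod_{i'<i}(1-\min\{\Theta_{i'},1\})$. The factors are independent, so $\E\phi_i=(1-\sigma)^i$. Thus $\Pr\{\cE_1\}\leq2^{-n}\leq\delta/4$.

\paragraph{Consider $\cE_2$ and $\cE_3$:} Replace the selection probability by its upper bound in \eqref{eq:select}. The codeword $V[m_2,i,b]$ is independent of $\phi_i$ and of all of Bob's codewords, and $\sum_vp_V(v)r(u,v)\rho^B_{f(u,v)}=\rho_u$. Averaging over this codeword gives
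\begin{equation}\label{eq:E2}
\Pr\{\cE_2\}\leq\sum_i\frac1{L_1}\sum_a\E\left\{\phi_i\,\tr\left[\rho_{U[m_1,i,a]}(\Id-\Pi_{m_1,i,a})\right]\right\}.
\end{equation}
Let $\Gamma$ attain $I_0^B$ and put $\Lambda_u=\bra{u}\Gamma\ket{u}$. For independent $U,U'\sim p_U$ we have
\[
\E\,\tr[\rho_U(\Id-\Lambda_U)]\leq\eps_1,\qquad\E\,\tr[\rho_{U'}\Lambda_U]=2^{-I_0^B}.
\]
Write $U=U[m_1,i,a]$. Fact~\ref{fact:pgm}, with $A=A_{m_1,i,a}$ and $A'=\Sigma-A$, bounds the trace in \eqref{eq:E2} by
\[
\tr[\rho_U(\Id-\Lambda_U)]+\sum_{(m',i',a')\neq(m_1,i,a)}(3/4)^{i'-i}\,\tr[\rho_{U[m',i',a']}\Lambda_U].
\]
Since $\phi_i$ is independent of $U$, the first term contributes at most $\sum_i(1-\sigma)^i\eps_1\leq\eps_1/\sigma$ to \eqref{eq:E2}.

Now take a competing codeword $U'=U[m',i',a']$. At most one factor of $\phi_i$ depends on $U'$, and we bound that factor by $1$. The other factors are independent of $(U,U')$ and of each other, and each has mean at most $\frac12$. Therefore $\E\{\phi_i\,\tr[\rho_{U'}\Lambda_U]\}\leq2^{1-i}\,2^{-I_0^B}$. All competitors together contribute at most
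\[
2\cdot2^{R_1}L_12^{-I_0^B}\sum_{i\geq0}(2/3)^i\sum_{i'\geq0}(3/4)^{i'}=24\cdot2^{R_1}L_12^{-I_0^B}\leq\frac{3\delta}8.
\]
So $\Pr\{\cE_2\}\leq\eps_1/\sigma+3\delta/8$, and in the same way $\Pr\{\cE_3\}\leq\eps_2/\sigma+3\delta/8$.

The three probabilities add up to at most $(\eps_1+\eps_2)/\sigma+\delta\leq\eps$. Fix a codebook whose average error is at most $\eps$. For each message pair, replace Alice's random input by the best input for the two fixed POVMs. This is the required code.\qed

\section{The classical-quantum separation}\label{sec:quantum}

Both separations use one entropy estimate. Let $X=(X_1,\dots,X_j)$ have distribution $\mu$, and let $q$ be a positive integer. For $S\subseteq[j]$ write $\mu(x_S)$ for the marginal probability of $x_S$, which is $1$ if $S$ is empty. Define
\begin{align}
a_\mu(x)&=\sum_{S\subseteq[j]}q^{|S|}\mu(x_S)=\sum_{x'}\mu(x')\prod_{i=1}^j\left(1+q\,\mathbf 1\{x'_i=x_i\}\right),\label{eq:a}\\
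\Phi&=j\log q-\E\log a_\mu(X).\nonumber
\end{align}
Parts (b) and (c) below are collision estimates in the style of the leftover hash lemma~\cite{ill}.

\begin{lemma}\label{lem:entropy}
\begin{enumerate}
\item[(a)] If $z_1,\dots,z_j$ are functions into $[q]$, then $H(z_1(X_1),\dots,z_j(X_j))\leq\Phi+j$.
\item[(b)] Suppose $X_i\in\F_q^k$, and $G_1,\dots,G_j$ are uniform in $\F_q^k$, independent of each other and of $X$. Then $H(G_1\cdot X_1,\dots,G_j\cdot X_j\mid G_1,\dots,G_j)\geq\Phi$.
\item[(c)] Let $\kappa\geq1$. Suppose that for each $i$ the unit vectors $\ket{\psi_{i,x}}$, with $x$ in the support of $X_i$, have pairwise squared overlaps at most $\kappa/q$. Then $\rho=\E\bigotimes_i\proj{\psi_{i,X_i}}$ has entropy at least $\Phi-j\log\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\nu(y)=(2q)^{-j}\sum_{x'}\mu(x')\prod_i(1+q\,\mathbf 1\{y_i=z_i(x_i')\})$ is a probability distribution on $[q]^j$. At $y=(z_i(x_i))_i$ it is at least $(2q)^{-j}a_\mu(x)$. The entropy is at most the expectation of $-\log\nu$.

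(b) Fix $x$. Given the $G_i$, consider the probability that $G_i\cdot X_i=G_i\cdot x_i$ for all $i$. Two distinct vectors collide with probability $1/q$, so this probability has mean at most $q^{-j}a_\mu(x)$. Apply Jensen's inequality to $-\log$ and average over $x\sim\mu$.

(c) Let $\ket{\psi_x}=\bigotimes_i\ket{\psi_{i,x_i}}$. By \eqref{eq:a}, $\bra{\psi_x}\rho\ket{\psi_x}\leq(\kappa/q)^ja_\mu(x)$. By Jensen's inequality in the eigenbasis of $\rho$,
\[
H(\rho)=-\E\bra{\psi_X}\log\rho\ket{\psi_X}\geq-\E\log\bra{\psi_X}\rho\ket{\psi_X}\geq\Phi-j\log\kappa.\qedhere
\]
\end{proof}

We also need the following weakened form of the Alicki--Fannes--Winter inequality.

\begin{fact}[\cite{winter}]\label{fact:afw}
If $\frac12\|\rho^{AR}-\sigma^{AR}\|_1\leq\tau\leq1$, then $|H(A|R)_\rho-H(A|R)_\sigma|\leq2\tau\log\dim A+2$.
\end{fact}

\subsection{The channel}
Let $d=2^\ell$, $k=\lfloor d/\ell^5\rfloor$ and $\cT=[d^k]$. Since $\ell\geq32$, we have $k\geq128$. For a sign vector $\xi\in\{\pm1\}^d$, indexed by $y\in\{0,1\}^\ell$, and for $u\in\{0,1\}^\ell$, put
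\[
\ket{\xi}=\frac1{\sqrt d}\sum_y\xi(y)\ket{y},\qquad D_u=\sum_y(-1)^{u\cdot y}\proj{y}.
\]
Then $D_uD_{u'}=D_{u\oplus u'}$, and for each $\xi$ the $d$ vectors $D_u\ket{\xi}$ form an orthonormal basis. Let $\Delta$ denote Hamming distance, so that $\|\ket{\xi}-\ket{\xi'}\|=2\sqrt{\Delta(\xi,\xi')/d}$.

By Lemma~\ref{lem:states} in Section~\ref{sec:existence}, there are sign vectors $(\xi_t)_{t\in\cT}$ with the following property.
\begin{enumerate}
\item[(P)] For every $\cA\subseteq\cT$ of size $n\geq1$ there are sign vectors $(\xi'_t)_{t\in\cA}$ such that
\[
\sum_{t\in\cA}\Delta(\xi_t,\xi_t')\leq\frac{nd}{\ell^2},\qquad|\bra{\xi'_t}D_u\ket{\xi'_{t'}}|^2\leq\frac{2\ln(2n^2d)}d\quad\text{for all $u$ and $t\neq t'$}.
\]
\end{enumerate}
The input alphabet is $\cX=\{0,1\}^\ell\times\cT$. On input $(u,t)$, Bob receives $D_u\ket{\xi_t}$ and Charlie receives $Z=z(u,t)$. The function $z:\cX\to[d]$ is chosen in the proof of part (a). Part (b) holds for every choice of $z$.

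\subsection{Proof of Theorem~\ref{thm:quantum}}

\paragraph{The achievable pair:} Let $T$ and $U$ be independent and uniform on $\cT$ and $\{0,1\}^\ell$. Set $X=(U,T)$ and $V=Z=z(U,T)$. In the $k$-fold state of Theorem~\ref{thm:seed}, the right side of \eqref{m2} is $H(Z^k)$, and that of \eqref{m3} is $I[U^k;B^k]+H(Z^k|U^k)$. It therefore suffices to show
\begin{equation}\label{eq:goal}
I[U^k;B^k]>k(\ell-5\log\ell-2),\qquad H(Z^k|U^k)>k(\ell-1).
\end{equation}

Given $T$, the state of $B^k$ is maximally mixed, so $H(B^k)=k\ell$. Given $U^k=u^k$, it is a unitary conjugate of $\E(\proj{\xi_T})^{\otimes k}$, which is supported on the symmetric subspace. Hence
\[
H(B^k|U^k)\leq\log\binom{d+k-1}{k}\leq k\log\frac{e(d+k)}k<k\log(4\ell^5),
\]
where we used $d/k\leq\frac{129}{128}\ell^5$. This is the first inequality in \eqref{eq:goal}.

Now choose the values of $z$ independently and uniformly. Suppose $u^k$ has $c$ distinct entries. Two different seeds then give the same string $(z(u_i,t))_{i\leq k}$ with probability $d^{-c}$. By Jensen's inequality,
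\[
\E_zH(Z^k|U^k=u^k)\geq-\log(d^{-k}+d^{-c})\geq c\ell-1.
\]
The mean of $c$ over $u^k$ is at least $k-k^2/(2d)$. So some function $z$ satisfies
\[
H(Z^k|U^k)\geq k\ell-\frac{k}{2\ell^4}-1>k(\ell-1).
\]
We fix this $z$, and part (a) follows.

\paragraph{The Marton sum rate:} Part (b) rests on the next claim.

\begin{claim}\label{claim:capable}
For every distribution of the input $X^j$,
\[
H(Z^j)-H(B^j)\leq j\,(2\log(j\ell)+13).
\]
\end{claim}

To deduce (b), take any auxiliaries $(W,U,V)$ for $\cN^{\otimes j}$. We have
\[
I[V;Z^j|W]-I[U;V|W]\leq I[V;Z^j|WU]\leq H(Z^j|WU).
\]
So the right side of \eqref{m3} is at most
\[
I[WU;B^j]+H(Z^j|WU)\leq j\ell+H(Z^j|WU)-H(B^j|WU).
\]
Applying the claim conditionally on each value of $(W,U)$ gives (b). We now prove the claim in three steps.

\paragraph{Reducing the support:} Keep the law of $Z^j$ fixed. The entropy $H(B^j)$ is concave in the conditional law of $X^j$ given $Z^j$. It is therefore minimized when $X^j$ is a function of $Z^j$. So we may assume that $X^j$ takes at most $d^j$ values.

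\paragraph{Perturbing the states:} Write $X_i=(U_i,T_i)$ and let $K_i=\lfloor-\log p_{T_i}(T_i)\rfloor$. This is a nonnegative integer with mean at most $H(T_i)\leq j\ell$. Comparison with the geometric distribution gives
\begin{equation}\label{eq:K}
H(K_i)\leq\log(e(j\ell+1)).
\end{equation}
The value of $K_i$ divides the support of $T_i$ into classes. A class has some size $n\leq d^j$, and each of its members has conditional probability at most $2/n$. Apply (P) to each class, and call the resulting vectors $\xi'_{i,t}$. Then $\E\,\Delta(\xi_{T_i},\xi'_{i,T_i})\leq2d/\ell^2$, and so
\[
\E\left\|\ket{\xi_{T_i}}-\ket{\xi'_{i,T_i}}\right\|\leq\frac{2\sqrt2}{\ell}<\frac3\ell.
\]
For $i=1,\dots,j$ in turn, replace Bob's $i$th output by $D_{U_i}\ket{\xi'_{i,T_i}}$. The trace distance of two pure states is at most the distance between their vectors. So each replacement moves the average state by at most $3/\ell$ in trace distance. It also leaves the marginal on the other $j-1$ systems unchanged. By Fact~\ref{fact:afw}, it changes the entropy by at most $8$. Calling the final systems $\tilde B^j$, we obtain
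\begin{equation}\label{eq:hybrid}
H(B^j)\geq H(\tilde B^j)-8j.
\end{equation}

\paragraph{Comparing the entropies:} Condition on $K^j=(K_1,\dots,K_j)$. In coordinate $i$, two distinct inputs with the same $t$ give orthogonal states. By (P), two inputs with different $t$ give perturbed states with squared overlap at most $2\ln(2d^{2j+1})/d\leq5j\ell/d$. Parts (a) and (c) of Lemma~\ref{lem:entropy}, with $q=d$ and $\kappa=5j\ell$, now yield
\[
H(\tilde B^j)\geq H(\tilde B^j|K^j)\geq H(Z^j|K^j)-j-j\log(5j\ell).
\]
Also $H(Z^j|K^j)\geq H(Z^j)-\sum_iH(K_i)$. With \eqref{eq:K} and \eqref{eq:hybrid}, this gives
\[
\tfrac1j\left(H(Z^j)-H(B^j)\right)\leq9+\log(5j\ell)+\log(e(j\ell+1))\leq2\log(j\ell)+13,
\]
because $5e\cdot\frac{33}{32}<16$. The claim and the theorem are proved.\qed

\section{The classical separation}\label{sec:classical}

\subsection{The channel}
Let $q=2^\ell$, $m=q^J$, $k=2J\ell$ and $s=3\ell$. By Lemma~\ref{lem:graph} in Section~\ref{sec:existence}, there is a bipartite graph on two disjoint copies of $\F_q^k$ whose edge set $E$ has two properties.
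\begin{enumerate}
\item[(G1)] $\log|E|\geq2k\ell-k-1$.
\item[(G2)] Every set of $v\leq4m$ vertices spans at most $sv$ edges.
\end{enumerate}
The input alphabet is $E$. On input $X=(P,Q)$, the channel draws fresh, independent, uniform vectors $G,G'\in\F_q^k$ and outputs
\[
Y=(G,\ G\cdot P),\qquad Z=(G',\ G'\cdot Q).
\]
The vectors $G$ and $G'$ are independent of the input, so both single-user capacities are at most $\log q=\ell$.

\subsection{Proof of Theorem~\ref{thm:classical}}

\paragraph{The achievable pair:} Let $T=X=(P,Q)$ be a uniform edge, and set $U=P$ and $V=Q$. Thus Alice sends the same edge $k$ times. Given $Y^k$, the vector $P$ lies in a known coset of the kernel of a uniform $k\times k$ matrix. This kernel has expected size $1+(q^k-1)q^{-k}<2$, so $H(P|Y^k)\leq1$. Likewise $H(Q|Z^k)\leq1$. By (G1), both $H(P)$ and $H(Q)$ are at least $\log|E|-k\ell\geq k\ell-k-1$. Since $k\geq4$,
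\begin{align*}
\min\{I[P;Y^k],\ I[Q;Z^k]\}&\geq k\ell-k-2>k(\ell-2),\\
I[P;Y^k]+I[Q;Z^k]-I[P;Q]&\geq\log|E|-2>2k(\ell-2).
\end{align*}
This proves part (a).

\paragraph{The Marton sum rate:} Let $j\leq J$, and take any $(W,U,V,X^j)$. From now on $P=(P_1,\dots,P_j)$ and $Q=(Q_1,\dots,Q_j)$ are the tuples of endpoints, and $\alpha,\beta$ denote their values. Let $A^j=(G_i\cdot P_i)_{i\leq j}$. Write $a_w$ and $a_{wu}$ for the function \eqref{eq:a} formed from the law of $P$ given $W=w$, and given $(W,U)=(w,u)$. Define $b_w$ and $b_{wv}$ in the same way from $Q$.

The vectors $G^j$ are independent of $(W,U,X^j)$. By Lemma~\ref{lem:entropy}(a), applied for each value of $G^j$, and by Lemma~\ref{lem:entropy}(b),
\begin{align*}
\tfrac12I[W;Y^j]+I[U;Y^j|W]&\leq\tfrac12j\ell+\tfrac12H(A^j|G^jW)-H(A^j|G^jWU)\\
&\leq\frac j2+\E\log\frac{a_{WU}(P)}{\sqrt{a_W(P)}}.
\end{align*}
The same holds for Charlie. Bounding the minimum in \eqref{m3} by the average, we see that the right side of \eqref{m3} is at most
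\[
j+\E\log\left(\frac{p(U|W)p(V|W)}{p(U,V|W)}\cdot\frac{a_{WU}(P)\,b_{WV}(Q)}{\sqrt{a_W(P)\,b_W(Q)}}\right).
\]
Condition on the value $w$ that maximizes this expectation, and drop $w$ from the notation. By Jensen's inequality, the right side of \eqref{m3} is at most $j+\log\Xi$, where
\[
\Xi=\sum_{u,v:\,p(u,v)>0}p(u)p(v)\sum_{\alpha,\beta}p(\alpha,\beta|u,v)\frac{a_u(\alpha)\,b_v(\beta)}{\sqrt{a(\alpha)\,b(\beta)}}.
\]

\paragraph{Removing the auxiliaries:} Expand $a_u(\alpha)b_v(\beta)$ by \eqref{eq:a} into $4^j$ terms, indexed by $S,S'\subseteq[j]$. With $I=S\cap S'$, such a term satisfies
\[
q^{|S|+|S'|}p(\alpha_S|u)p(\beta_{S'}|v)\leq q^{j+|I|}p(\alpha_I|u)p(\beta_I|v).
\]
In the denominator, use
\[
a(\alpha)\geq a^I(\alpha_I):=\sum_{K\subseteq I}q^{|K|}p(\alpha_K),\qquad b(\beta)\geq b^I(\beta_I):=\sum_{K\subseteq I}q^{|K|}p(\beta_K).
\]
The resulting ratio depends on $(\alpha,\beta)$ only through $(\alpha_I,\beta_I)$. The probability $p(\alpha_I,\beta_I|u,v)$ is at most $1$, and it vanishes unless $(\alpha_i,\beta_i)\in E$ for all $i\in I$. Replace it by the indicator of this condition, and sum over all $u$ and $v$. We get
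\begin{equation}\label{eq:Xi}
\Xi\leq(4q)^j\max_{I\subseteq[j]}\Xi_I,\qquad\Xi_I=\sum_{(\alpha_I,\beta_I)\in E^I}\frac{q^{|I|}\,p(\alpha_I)\,p(\beta_I)}{\sqrt{a^I(\alpha_I)\,b^I(\beta_I)}}.
\end{equation}

\begin{claim}\label{claim:Xi}
$\Xi_I\leq2sj+(4s\sqrt q)^j\leq(8s\sqrt q)^j$ for every $I\subseteq[j]$.
\end{claim}

With \eqref{eq:Xi}, the claim gives
\[
\SR_j(\cN)\leq1+\log(32\,s\,q^{3/2})=\tfrac32\ell+\log(3\ell)+6,
\]
which implies part (b).

It remains to prove the claim. In coordinate $i$, call a left vertex \emph{heavy} if $P_i$ equals it with probability greater than $1/m$, and \emph{light} otherwise. Classify the right vertices in the same way using $Q_i$. Each coordinate has at most $2m$ heavy vertices. We split the sum $\Xi_I$ into two parts.

\paragraph{Tuples in which some edge has two light ends:} Fix a coordinate $i$. The vector $m\,p_{P_i}$, restricted to light vertices, has entries in $[0,1]$ and sum at most the integer $m$. It is therefore a convex combination of indicator vectors of sets of size at most $m$. The same is true for $Q_i$. By (G2), two such sets span at most $2sm$ edges. Hence the sum of $p(\alpha_i)p(\beta_i)$ over edges with two light ends is at most $2s/m$. We have $a^I,b^I\geq1$ and $q^{|I|}\leq m$. Summing over $i\in I$, these tuples contribute at most $2sj$ to $\Xi_I$.

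\paragraph{Tuples in which every edge has a heavy end:} Let $E_i$ be the graph of edges that have a heavy end in coordinate $i$. We first show that every nonempty induced subgraph of $E_i$ has a vertex of degree at most $2s$.

If the subgraph has at most $2m$ light vertices, it has at most $4m$ vertices, and (G2) bounds its average degree by $2s$. Otherwise pick $2m$ of its light vertices. All their edges in $E_i$ lead to heavy vertices, so by (G2) they have at most $4ms$ edges in total. One of them therefore has degree at most $2s$.

Delete such vertices one after another, and let each vertex \emph{own} the edges deleted with it. Each vertex numbers its own edges by distinct elements of $[2s]$. The \emph{type} of an edge of $E_i$ consists of its number and the side of its owner. There are $4s$ types, and an edge is determined by its type and its owner.

Fix a type for each $i\in I$, and consider the tuples with these types. Let $K$ be the set of coordinates whose owner is on the left, and let $K'=I\setminus K$. For these tuples, $\beta_K$ is a function of $\alpha_K$, and $\alpha_{K'}$ is a function of $\beta_{K'}$. In particular, a tuple is determined by $(\alpha_K,\beta_{K'})$. Now use
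\[
a^I(\alpha_I)\geq q^{|K'|}p(\alpha_{K'}),\qquad b^I(\beta_I)\geq q^{|K|}p(\beta_K),
\]
together with $1/\sqrt{xy}\leq\frac12(1/x+1/y)$. Each nonzero summand of $\Xi_I$ is then at most
\[
\frac{q^{|I|/2}\,p(\alpha_I)\,p(\beta_I)}{\sqrt{p(\alpha_{K'})\,p(\beta_K)}}\leq\frac{q^{|I|/2}}2\Big(p(\alpha_K|\alpha_{K'})\,p(\beta_{K'})+p(\alpha_K)\,p(\beta_{K'}|\beta_K)\Big).
\]
To sum the first product, fix $\beta_{K'}$, which also fixes $\alpha_{K'}$. Sum over $\alpha_K$, and then over $\beta_{K'}$. The result is at most $1$. The second product is treated symmetrically. So each of the $(4s)^{|I|}$ choices of types contributes at most $q^{|I|/2}$, for a total of at most $(4s\sqrt q)^j$. The claim and the theorem are proved.\qed

\section{Existence of good codewords, states and graphs}\label{sec:existence}
We now supply the three probabilistic lemmas used above. The first is a second-moment covering lemma, like those in \cite{rsw,lyv}. It constrains only the product of the two band widths.

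\begin{lemma}\label{lem:cover}
Suppose $p_{UV}(\cG)=\mu$ and $r\leq\lambda$ on $\cG$. Let $\tilde r$ equal $r$ on $\cG$ and $0$ elsewhere. Let $U_1,\dots,U_{L_1}\sim p_U$ and $V_1,\dots,V_{L_2}\sim p_V$ be independent, and let $\Theta$ be the average of $\tilde r(U_a,V_b)$ over all $(a,b)$. Then
\[
\E\min\{\Theta,1\}\geq\mu-\sqrt{\frac{\lambda}{2L_1L_2}}.
\]
\end{lemma}

\begin{proof}
Put $g(u)=1-\E\,\tilde r(u,V_1)$ and $h(v)=1-\E\,\tilde r(U_1,v)$. Both take values in $[0,1]$ and have mean $1-\mu$. Let $r'(u,v)=g(u)h(v)/(1-\mu)$, or $r'=0$ if $\mu=1$. Then $\hat r=\tilde r+r'$ has mean $1$ in each argument, whatever the value of the other. The variables $\hat r(U_a,V_b)$ are therefore pairwise uncorrelated. Under $p_U\times p_V$,
\[
\E\hat r^2=\E\tilde r^2+2\E\tilde rr'+\E r'^2\leq\lambda\mu+2\lambda(1-\mu)+1\leq2\lambda+1.
\]
So their average $\hat\Theta$ has mean $1$ and variance at most $2\lambda/(L_1L_2)$. Since $\Theta\leq\hat\Theta$,
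\[
\mu-\E\min\{\Theta,1\}=\E(\Theta-1)_+\leq\E(\hat\Theta-1)_+=\tfrac12\E|\hat\Theta-1|\leq\sqrt{\frac{\lambda}{2L_1L_2}}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:states}
With the parameters of Section~\ref{sec:quantum}, some family $(\xi_t)_{t\in\cT}$ has property (P).
\end{lemma}

\begin{proof}
Choose all signs independently and uniformly. Fix $\cA$ of size $n$. Call a point of the cube $\{\pm1\}^{nd}$ \emph{good} if its $n$ rows satisfy the overlap bound in (P). For $t\neq t'$, the number $\bra{\xi_t}D_u\ket{\xi_{t'}}$ is an average of $d$ independent uniform signs. By Hoeffding's inequality it violates the bound with probability at most $1/(n^2d)$. There are at most $n^2d/2$ choices of $\{t,t'\}$ and $u$, so at least half of the cube is good.

Let $\Delta_{\cA}$ be the Hamming distance from $(\xi_t)_{t\in\cA}$ to the good set, and let $\theta$ be its mean. For $x\geq0$, the bounded differences inequality~\cite{mcd} gives
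\[
\tfrac12\leq\Pr\{\Delta_{\cA}=0\}\leq e^{-2\theta^2/(nd)},\qquad\Pr\{\Delta_{\cA}\geq x\}\leq e^{-2(x-\theta)_+^2/(nd)}.
\]
Multiply these and use $\theta^2+(x-\theta)_+^2\geq x^2/2$ to get $\Pr\{\Delta_{\cA}\geq x\}\leq2e^{-x^2/(nd)}$. With $x=nd/\ell^2$, this shows that $\cA$ violates (P) with probability at most $2e^{-nd/\ell^4}$. There are at most $d^{kn}\leq2^{nd/\ell^4}$ sets of size $n$. Since $d/\ell^4\geq2^{12}$, the total failure probability is at most $2\sum_{n\geq1}(2/e)^{nd/\ell^4}<1$.
\end{proof}

\begin{lemma}\label{lem:graph}
With the parameters of Section~\ref{sec:classical}, some graph satisfies (G1) and (G2).
\end{lemma}

\begin{proof}
Each side has $q^k=m^{2\ell}$ vertices. Include each possible edge independently with probability $2^{-k}=m^{-2}$. Then $\E|E|=2^{2k\ell-k}\geq2^{12}$. By Chebyshev's inequality, (G1) fails with probability at most $4/\E|E|<\frac12$.

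A set of $v\leq4m$ vertices contains at most $v^2/4\leq mv$ possible edges. It spans at least $sv$ edges with probability at most $(em/s)^{sv}m^{-2sv}\leq m^{-3\ell v}$. There are at most $(2m^{2\ell})^v$ sets of size $v$. So (G2) fails with probability at most $\sum_{v\geq1}(2m^{-\ell})^v\leq\frac17$, because $m^\ell\geq16$.
\end{proof}

\section{Asymptotics}\label{sec:asymptotics}
Finally we derive the inner bound with a seed, and show that the factors $2$ and $\frac43$ cannot be exceeded.

\subsection{Proof of Theorem~\ref{thm:seed}}
Draw $T$, and then draw $k$ copies of $(W,U,V,X)$ independently given $T$. The state in the theorem is the one obtained by sending $X^k$ through $\cN^{\otimes k}$, with auxiliaries $(W^k,U^k,V^k)$. The general statement is thus Theorem~\ref{thm:marton} for $\cN^{\otimes k}$.

Our two examples have constant $W$, and this case also follows from Theorem~\ref{thm:oneshot}. Consider the channel that maps $(u^k,v^k)$ to the corresponding conditional state of $B^kC^k$. On pairs of probability zero, let it output the state of a fixed input. Alice can simulate this channel with $k$ uses of $\cN$ and private randomness.

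Apply Theorem~\ref{thm:oneshot} to $n$ independent copies of it, with $f$ the identity, $\eps_1=\eps_2=\delta=\eta$ and $\eps_\infty=\gamma=\frac14$. By the direct part of the quantum Stein lemma~\cite{hiaipetz}, $I_0^B\geq nI[U^k;B^k]-o(n)$ for every $\eta\in(0,1)$, and likewise for $I_0^C$. By the law of large numbers, $I_\infty\leq nI[U^k;V^k]+o(n)$. Hence for large $n$, message sets of sizes $\lceil2^{nkR_1}\rceil$ and $\lceil2^{nkR_2}\rceil$ satisfy \eqref{a1}--\eqref{a3}, and the error is at most $5\eta$. Alice's private randomness can be fixed without increasing the average error. Since $\eta$ is arbitrary, $(R_1,R_2)\in\cC(\cN)$.\qed

\subsection{Proof of Theorem~\ref{thm:tight}}
Let $(R_1,R_2)\in\cC(\cN)$ and $R=R_1+R_2$. We may assume $R>0$.

\paragraph{Classical-quantum channels:} The single-user converse gives $R_1\leq\max_{p_X}I[X;B]$ and $R_2\leq\max_{p_X}I[X;C]$. Let $W$ be a fair coin. On heads, let $U=X$ have Bob's optimal distribution and let $V$ be constant. On tails, let $V=X$ have Charlie's optimal distribution and let $U$ be constant. Then $I[U;B|W]\geq R_1/2$, $I[V;C|W]\geq R_2/2$ and $I[U;V|W]=0$. So $(R_1/2,R_2/2)$ satisfies \eqref{m1}--\eqref{m3}.

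\paragraph{Classical channels:} By the outer bound of Nair and El Gamal~\cite{ne}, there are random variables $(U_0,V_0,X)$, with $X$ the channel input, such that
\begin{align*}
R_1&\leq I[U_0;Y],&R&\leq I[U_0;Y]+I[X;Z|U_0],\\
R_2&\leq I[V_0;Z],&R&\leq I[V_0;Z]+I[X;Y|V_0].
\end{align*}
Toss an independent coin that shows heads with probability $t=R_2/R$. On heads, let $W=(1,U_0)$ and $V=X$, with $U$ constant. On tails, let $W=(2,V_0)$ and $U=X$, with $V$ constant. Then $I[U;V|W]=0$, and
\begin{align*}
I[WU;Y]&=tI[U_0;Y]+(1-t)I[X;Y]\geq R_1,\\
I[WV;Z]&=tI[X;Z]+(1-t)I[V_0;Z]\geq R_2.
\end{align*}
Moreover $I[V;Z|W]=tI[X;Z|U_0]$ and $I[U;Y|W]=(1-t)I[X;Y|V_0]$. The right side of \eqref{m3} is the smaller of the two quantities
\begin{align*}
I[WU;Y]+I[V;Z|W]&\geq tR+(1-t)R_1,\\
I[WV;Z]+I[U;Y|W]&\geq(1-t)R+tR_2.
\end{align*}
Both lower bounds equal $R-R_1R_2/R$, which is at least $\frac34R$. Hence $\frac34(R_1,R_2)\in\cM(\cN)$.\qed

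\end{document}
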